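\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{rk}{Remark}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\overline\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Regularity of Schr\"odinger's functional equation up to the boundary, uniformly in the noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Caffarelli's global regularity theory for optimal transport holds for Schr\"odinger's functional equation, uniformly in the noise level $\e$.
For densities bounded above and below on arbitrary bounded convex domains, the Schr\"odinger potentials obey a global $C^{1,\beta}$ estimate and Monge--Amp\`ere inequalities with constants independent of $\e$.
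For H\"older densities on convex $C^{1,1}$ domains, their Hessians are bounded above and below up to the boundary, and their gradients converge uniformly to the Brenier map at the exact rate $\sqrt\e$.
The upper bounds hold for general costs whenever the Kantorovich potentials are regular.
As applications, we obtain Lipschitz dependence on a marginal in the Wasserstein distance, uniformly in $\e$, and $C^1$ convergence in the zero noise construction of moment measures.
\end{abstract}

\section{Introduction}

In 1931 E. Schr\"odinger \cite{S} asked how a large cloud of independent Brownian particles has most likely moved, given its distribution at two different times.
The answer is determined by a pair of integral equations (see \cite{B,J} for their solution and \cite{Leo} for a survey).
T. Mikami \cite{M04} showed that the zero noise limit solves Monge's problem with a quadratic cost.
Under the name of entropic optimal transport, these equations are now a standard way to approximate and to compute optimal transport maps.

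We recall the equations.
Let $\mu_1,\mu_2$ be compactly supported probability measures on $\R^d$, let $s\in C(\R^d\times\R^d)$ and let $\e>0$.
Schr\"odinger's functional equation for the kernel $\exp(s/\e)$ reads
\begin{equation}\label{sys}
\begin{cases}
\displaystyle\varphi_\e(x)=\e\log\int\exp\Big(\frac{s(x,y)-\psi_\e(y)}{\e}\Big)\mu_2(dy),&x\in\R^d,\\[3mm]
\displaystyle\psi_\e(y)=\e\log\int\exp\Big(\frac{s(x,y)-\varphi_\e(x)}{\e}\Big)\mu_1(dx),&y\in\R^d.
\end{cases}
\end{equation}
It has a solution, which is unique up to $(\varphi_\e+a,\psi_\e-a)$, $a\in\R$.
The measure
\begin{equation}\label{pi}
\pi_\e(dxdy):=\exp\Big(\frac{s(x,y)-\varphi_\e(x)-\psi_\e(y)}{\e}\Big)\mu_1(dx)\mu_2(dy)
\end{equation}
minimizes $\e H(\pi|\mu_1\times\mu_2)-\int s\,d\pi$ among the couplings of $\mu_1$ and $\mu_2$, where $H$ is the relative entropy.
We write $(X,Y)$ for a random vector with law $\pi_\e$.
Formula (\ref{pi}) defines its conditional laws for every $x$ and every $y$.
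The Brownian case is $s(x,y)=\la x,y\ra$, since the remaining factors of the Gaussian kernel can be absorbed in the unknowns.
In that case
\begin{equation}\label{der}
\nabla\varphi_\e(x)=E[Y|X=x],\qquad \nabla^2\varphi_\e(x)=\e^{-1}{\rm Cov}(Y|X=x).
\end{equation}

In \cite{M}, Mikami proved that the solution depends continuously on the kernel and on the marginals in the weak topology.
He then let $\e\to0$ to construct a convex function with a prescribed moment measure.
The continuity theorem needs a positive limit kernel, so it gives no information as $\e\to0$.
Likewise, the bound $\nabla^2\varphi_\e\le C/\e$, which follows from (\ref{der}), is lost in the limit.

The limit itself, Brenier's potential $\varphi_0$, is very regular.
L. Caffarelli \cite{C92} proved that it is globally $C^{1,\beta}$ for densities bounded above and below on convex domains.
For H\"older densities it is $C^{2,\alpha}$ up to the boundary, by the work of Caffarelli \cite{C96}, Urbas \cite{U}, Chen--Liu--Wang \cite{CLW} and Collins--Tong \cite{CT}.
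This raises the question whether $\varphi_\e$ has the same regularity uniformly in $\e$.
The question matters because Hessian bounds for the potentials are the input of the sharpest stability estimates for (\ref{sys}) (see \cite{CCGT,DNP}).

Two kinds of uniform estimates are known.
The first are versions of Caffarelli's contraction theorem \cite{FGP,CP,Con}.
They need convexity-type bounds for the logarithms of the densities, and the upper Hessian bound needs a first marginal that is positive on all of $\R^d$.
The second, which are the closest to our work, are the interior estimates of Gvalani and Koch \cite{GK1,GK2}.
They include interior Hessian bounds for H\"older densities.
On the convergence of the potentials, see \cite{NW} for qualitative results, \cite{PNW,MP} for integrated estimates, and \cite{LR} for locally uniform rates.
To our knowledge, no estimate of Caffarelli's type that is uniform in $\e$ was known up to the boundary.

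In this paper we answer the question in both of Caffarelli's settings.
Theorem \ref{T1} gives the global $C^{1,\beta}$ estimate with no continuity of the densities and no smoothness of the domains.
It also shows that $\varphi_\e$ itself satisfies Monge--Amp\`ere inequalities, so the classical interior theory applies to it directly.
Theorem \ref{T2} gives the global Hessian bound, for general $s$.
For smooth densities on smooth uniformly convex domains, it yields the exact orders
\[
\mathop{\rm osc}_{\Om_1}(\varphi_\e-\varphi_0)\asymp\e,\quad
\sup_{\Om_1}|\nabla(\varphi_\e-\varphi_0)|\asymp\sqrt\e,\quad
\sup_{\Om_1}|\nabla^2(\varphi_\e-\varphi_0)|\asymp1
\]
as $\e\to0$, where $\Om_1$ is the domain carrying $\mu_1$.
In particular, $C^{1,1}$ is the best regularity that can hold uniformly in $\e$.

The proof of Theorem \ref{T1} uses Caffarelli's centered sections and a comparison of masses, as in \cite{C92,JS}.
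The new ingredient is that the conditional laws of $\pi_\e$ are comparable to log-concave measures, which replaces the transport equation at all heights above $\e$.
Theorem \ref{T2} is proved by a blow-up argument, in the tradition of the compactness method of \cite{AL}.
We blow up at the scale of the largest error in the gradient.
A Liouville theorem shows that the limit is a translation, and a duality estimate for a linear Neumann problem shows that the translation vanishes.
No boundary layer has to be constructed.

Section 2 contains the results, section 3 the lemmas, and section 4 the proofs of the results.

\section{Main result}

We write $B_r(x)$ for the open ball, $B_r:=B_r(0)$, and $|E|$ for the Lebesgue measure of $E$.
The letters $C,c$ denote positive constants independent of $\e$, and $a\asymp b$ means $ca\le b\le Ca$.
The measure $\mu_i$ has a density $f_i$ that vanishes outside a bounded open set $\Om_i$, $i=1,2$.
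All assumptions are symmetric in the two variables, so every statement on $\varphi_\e$ has a counterpart for $\psi_\e$.

\medskip\noindent
(A1) $s(x,y)=\la x,y\ra$, the sets $\Om_i$ are convex, and $\kappa^{-1}\le f_i\le\kappa$ on $\Om_i$.

\begin{thm}\label{T1}
Suppose that (A1) holds.
There exist $\beta\in(0,1)$, depending only on $d,\kappa$, and $C,c$, depending only on $d,\kappa,\Om_1,\Om_2$, such that for all $\e>0$,
\begin{align}
&|\nabla\varphi_\e(x)-\nabla\varphi_\e(x')|\le C|x-x'|^\beta,\quad x,x'\in\R^d,\label{hol}\\
&\det\nabla^2\varphi_\e(x)\le C,\quad x\in\Om_1,\label{maup}\\
&\det\nabla^2\varphi_\e(x)\ge c,\quad x\in\Om_1,\ {\rm dist}(x,\partial\Om_1)\ge C\e^{\beta/(1+\beta)}.\label{malow}
\end{align}
\end{thm}

\begin{co}\label{CW}
Under (A1), there exists $\gamma>0$ such that $\{\nabla^2\varphi_\e\}_{\e>0}$ is bounded in $L^{1+\gamma}_{loc}(\Om_1)$.
\end{co}

Given $P_1$ and $r>0$, the construction in \cite[Theorem 2.2]{M} produces densities $p_\e$ on $B_r$ proportional to $\exp(-\varphi_\e)$, where $\varphi_\e$ solves (\ref{sys}) for $\mu_1=p_\e dx$, $\mu_2=P_1$ and $s=\la x,y\ra$.
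Along a subsequence, $p_\e$ converges to a density $p_0$ such that $P_1$ is the moment measure of $-\log p_0$.

\begin{co}\label{CM}
Suppose that the density of $P_1$ is bounded above and below on a bounded open convex set and vanishes outside it.
Then $\{\log p_\e\}_{\e>0}$ is bounded in $C^{1,\beta}(\overline B_r)$ for some $\beta>0$.
In particular, the convergence above holds in $C^1(\overline B_r)$.
\end{co}

We turn to second derivatives. Let $0<\alpha<1$.

\medskip\noindent
(A2) $\Om_i$ is connected and has a $C^{1,\alpha}$ boundary, $f_i\in C^\alpha(\bO_i)$ is positive on $\bO_i$, and $s\in C^{2,\alpha}_{loc}(\R^d\times\R^d)$.

\medskip\noindent
(A3) There exist $\varphi_0\in C^{2,\alpha}(\bO_1)$, $\psi_0\in C^{2,\alpha}(\bO_2)$ and a $C^{1,\alpha}$ diffeomorphism $T:\bO_1\to\bO_2$ with $T_\#\mu_1=\mu_2$ such that
\[
\Gamma(x,y):=\varphi_0(x)+\psi_0(y)-s(x,y)\ge0\quad\hbox{on }\bO_1\times\bO_2,
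\]
with equality exactly when $y=T(x)$. Besides, $\det\nabla^2_{xy}s(x,T(x))\ne0$ on $\bO_1$.

\medskip\noindent
(A4) (A2) and (A3) hold with one more derivative for each of $\partial\Om_i$, $f_i$, $s$, $\varphi_0$, $\psi_0$ and $T$.

\medskip
(A3) says that the problem without noise has a regular solution. No convexity is assumed.

\begin{thm}\label{T2}
Suppose that (A2) and (A3) hold. Then for $0<\e\le1$,
\begin{equation}\label{main}
|\nabla\varphi_\e-\nabla\varphi_0|\le C\sqrt\e,\qquad|\nabla^2\varphi_\e|\le C\quad\hbox{on }\bO_1,
\end{equation}
and on $\Om_1\times\Om_2$,
\begin{equation}\label{gauss}
c\,\e^{-d/2}e^{-C|y-T(x)|^2/\e}\le\frac{\pi_\e(dxdy)}{dxdy}\le C\e^{-d/2}e^{-c|y-T(x)|^2/\e}.
\end{equation}
If (A4) holds, then also ${\rm osc}_{\Om_1}(\varphi_\e-\varphi_0)\le C\e$.
\end{thm}

The following is the unconditional form of Theorem \ref{T2} in Caffarelli's setting.

\begin{co}\label{CC}
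Suppose that $s=\la x,y\ra$, that $\Om_i$ is convex with a $C^{1,1}$ boundary, and that $f_i$ is positive and H\"older continuous on $\bO_i$, $i=1,2$.
Let $\varphi_0$ be Brenier's potential. Then for $0<\e\le1$,
\begin{equation}\label{two}
cI\le\nabla^2\varphi_\e\ \hbox{ on }\bO_1,\qquad\nabla^2\varphi_\e\le CI\ \hbox{ on }\R^d,
\end{equation}
and for all sufficiently small $\e$,
\begin{equation}\label{sharp}
\sup_{\Om_1}|\nabla\varphi_\e-\nabla\varphi_0|\asymp\sqrt\e,\qquad\sup_{\Om_1}|\nabla^2\varphi_\e-\nabla^2\varphi_0|\asymp1.
\end{equation}
If (A4) holds, then ${\rm osc}_{\Om_1}(\varphi_\e-\varphi_0)\asymp\e$.
\end{co}

\begin{rk}{\rm
(A4) holds for smooth positive densities on smooth uniformly convex domains \cite{C96,U}.
By (\ref{sharp}) and the Arzel\`a--Ascoli theorem, the Hessians $\nabla^2\varphi_\e$ are never equicontinuous on $\bO_1$, however smooth the data are.}
\end{rk}

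The last corollary is a quantitative form of the weak continuity in \cite{M} that survives the zero noise limit.
The perturbed marginal is arbitrary and may be discrete. We write $W_2$ for the $2$-Wasserstein distance.

\begin{co}\label{CS}
Under the assumptions of Corollary \ref{CC}, there exists $C$ with the following property.
For $0<\e\le1$ and any compactly supported probability measure $\mu_2'$ on $\R^d$, the measure $\pi'_\e$ defined by (\ref{pi}) for $(\mu_1,\mu_2')$ satisfies
\[
W_2(\pi'_\e,\pi_\e)\le CW_2(\mu_2',\mu_2).
\]
\end{co}

\begin{rk}{\rm
The constants in Theorem \ref{T2} come from a compactness argument and are not explicit.
For H\"older densities on arbitrary convex domains, $\varphi_0$ is $C^{1,\beta}$ for every $\beta<1$ \cite{CT}.
We do not prove that this holds uniformly in $\e$.}
\end{rk}

\section{Lemmas}

\subsection{Lemmas for the proof of Theorem \ref{T1}}

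In this subsection (A1) holds, and we omit the index $\e$.
The functions $\varphi$ and $\psi$ are convex, so the first lemma applies to all conditional laws of $\pi$.
It collects standard facts on log-concave measures.

\begin{lm}\label{Llc}
Let $U\subset\R^d$ be bounded, open and convex, let $F$ be continuous and convex on $\overline U$ with minimum $0$, and let $0<\sup_Uf\le\kappa^2\inf_Uf<\infty$.
Let $P$ be the probability measure on $U$ proportional to $fe^{-F}dy$.
Denote its mean by $m$ and its covariance by $\Sigma$, and put $\Lambda(\theta):=\log\int e^{\la\theta,y-m\ra}P(dy)$.
With constants depending only on $d,\kappa$:

\noindent(i) $\int F\,dP\le C$.

\noindent(ii) $e^{-F(m)}/\int_Ue^{-F}dy\asymp(\det\Sigma)^{-1/2}$.

\noindent(iii) $\Lambda(\theta)\ge c|\Sigma^{1/2}\theta|-C$ for all $\theta$, and $\Lambda(\theta)\le C$ if $|\Sigma^{1/2}\theta|\le c$.
\end{lm}
(Proof)
The statements are affine invariant. By John's lemma we may assume that $B_1\subset\{F\le1\}\subset\overline B_d$.
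By convexity, $F(y)\ge|y|/(2d)-2$.
Hence $\int_Ue^{-F}\asymp1$, and the density of $P$ is at most $Ce^{-F}\le Ce^{-|y|/(2d)}$ and at least $c$ on $B_1$.
This gives (i), $|m|\le C$, $cI\le\Sigma\le CI$ and the upper bound in (iii).
By Jensen's inequality and (i), $0\le F(m)\le C$, which gives (ii).
For a unit vector $e$, the variable $Z=\la e,y-m\ra$ has mean $0$, variance at least $c$ and fourth moment at most $C$.
Thus $P(Z\ge c)\ge c$, which gives the lower bound in (iii). $\Box$

\medskip
We extend $\varphi|_{\bO_1}$ as in \cite{C92}:
\[
v(y):=\max_{x\in\bO_1}\{\la x,y\ra-\varphi(x)\},\qquad u(x):=\max_{y\in\bO_2}\{\la x,y\ra-v(y)\},\qquad x,y\in\R^d.
\]
Since $\nabla\varphi$ takes values in $\bO_2$, we have $u=\varphi$ on $\bO_1$.
The Legendre transform $u^*$ equals $v$ on $\bO_2$ and $+\infty$ elsewhere.
The graph of $u$ contains no line.
Hence, by \cite{C92}, for any $z\in\R^d$ and $h>0$ there is an affine function $\ell$ with $\ell(z)=u(z)+h$ such that $S:=\{u<\ell\}$ is bounded and has barycenter $z$.
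We call $S$ the centered section at $z$ of height $h$.

\begin{lm}\label{Lalex}
There exist $K\ge1$ and $\eta\in(0,1)$, depending only on $d,\kappa$, with the following property.
Let $S=\{u<\ell\}$ be the centered section at $z\in\bO_1$ of height $h\ge K\e$.
If $\ell(x_1)-u(x_1)\ge h/2$, then $z+(1+\eta)(x_1-z)\in S$.
\end{lm}
(Proof)
In this proof all constants depend only on $d,\kappa$.
Substitute $x=z+M\tilde x$ and $y=\nabla\ell+h(M^{-1})^t\tilde y$, and replace $\varphi,\psi$ by $(\varphi-\ell)/h$ and $(\psi-\la z,y\ra+\ell(z))/h$.
This preserves (\ref{sys}), with $\e$ replaced by $\delta:=\e/h\le1/K$.
It also preserves the definitions of $u,v$ and the bounds $\sup f_i\le\kappa^2\inf f_i$.
By a suitable choice of the matrix $M$ we may therefore assume that
\[
z=0,\quad u(0)=-1,\quad B_1\subset S=\{u<0\}\subset B_R,\quad R=R(d).
\]
By convexity, $u(x)\ge|x|/R-R-2$ on $\R^d$. In particular $u^*(0)<\infty$, so $0\in\bO_2$.
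Since $u\le0$ on $B_1$, we have $v(y)\ge|y|$ on $\bO_2$.
Since $0\in\bO_1$ and $\Om_1$ is convex,
\begin{equation}\label{dbl}
\mu_1(B_{tr})\le\kappa^2t^d\mu_1(B_r),\quad t\ge1,\ r>0.
\end{equation}

We first bound $\mu_1(S)$ from above.
From (\ref{dbl}), the lower bound on $u$, and $\delta\le1$,
\[
\psi(0)=\delta\log\int e^{-u/\delta}d\mu_1\le\delta\log\mu_1(B_1)+C.
\]
Let $y\in\bO_2$, and let $x_y\in\bO_1$ attain the maximum in the definition of $v(y)$.
On the set $\frac34x_y+\frac14(\Om_1\cap B_1)$, concavity gives $\la x,y\ra-u(x)\ge\frac34v(y)-\frac14|y|\ge|y|/2$.
This set has $\mu_1$-measure at least $c\mu_1(B_1)$. Hence
\[
\psi(y)\ge|y|/2+\delta\log\mu_1(B_1)-C\ge\psi(0)+|y|/2-C.
\]
For $x\in B_{1/4}$, the law of $Y$ given $X=x$ is therefore of the form in Lemma \ref{Llc}, with $F(y)\ge\delta F(y)\ge|y|/4-C$.
By Lemma \ref{Llc} (i), it gives mass at least $1/2$ to a ball $B_{R_1}$, $R_1=R_1(d,\kappa)$.
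Thus $\mu_1(B_{1/4})\le2\mu_2(B_{R_1})$, and by (\ref{dbl}),
\begin{equation}\label{up}
\mu_1(S)\le C\inf_{\Om_2}f_2.
\end{equation}

Suppose now that $u(x_1)\le-1/2$ and $(1+\eta)x_1\notin S$.
Then there is a unit vector $e$ with $\la e,x-x_1\ra\le\eta R$ on $S$.
Let $Q$ be the convex hull of $B_{1/(8R)}$ and the point $e/(4\eta R)$, so that $|Q|\ge c/\eta$.
For $y\in Q$ we have $\la y,x-x_1\ra\le1/4$ on $\overline S$. Hence
\[
u(x)-\la x,y\ra\ge u(x_1)-\la x_1,y\ra+1/4
\]
on $\partial S$ and, by convexity, everywhere outside $S$.
It follows that $u^*(y)<\infty$, that is, $y\in\bO_2$.
It also follows that $\varphi(x)-\la x,y\ra+v(y)\ge1/4$ on $\Om_1\setminus S$.
So the law of $X$ given $Y=y$ is of the form in Lemma \ref{Llc}, with $F\ge1/(4\delta)\ge K/4$ outside $S$.
If $K$ is large, it gives mass at least $1/2$ to $S$. Therefore
\[
(c/\eta)\inf_{\Om_2}f_2\le\mu_2(Q)\le2\mu_1(S).
\]
This contradicts (\ref{up}) if $\eta$ is small. $\Box$

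\begin{lm}\label{Lconv}
There exists $p=p(d,\kappa)>2$ with the following property.
If $y\in\R^d$ and $x_y$ minimizes $\varphi-\la\cdot,y\ra$ on $\bO_1$, then
\begin{equation}\label{conv}
\varphi(x)-\varphi(x_y)-\la y,x-x_y\ra\ge c|x-x_y|^p-K\e,\quad x\in\bO_1.
\end{equation}
\end{lm}
(Proof)
Fix $z\in\bO_1$ and a unit vector $e$.
Let $q(t)\ge0$ be $u(z+te)$ minus a supporting affine function at $t=0$, and put $\omega(t):=q(t)+q(-t)$.
Call a triple $(a,b,h)$ of positive numbers admissible if
\[
h\ge K\e,\qquad1/d\le a/b\le d,\qquad q(-a)\le h,\qquad q(b)\le h.
\]
We show that there is then an admissible triple $(a',b',2(d+1)h)$ with $a'b'\ge(1+\eta)ab$.

Let $\{u<\ell\}$ be the centered section at $z$ of height $2h$.
It meets the line $z+\R e$ in an interval $-a_1<t<b_1$, and $1/d\le a_1/b_1\le d$ because $z$ is its barycenter.
On this line $\ell-u=2h+\sigma t-q(t)$ for some $\sigma$, and by symmetry we may assume that $\sigma\ge0$.
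Then $\ell-u\ge h$ at $t=b$, so $b_1\ge(1+\eta)b$ by Lemma \ref{Lalex}.
From $0\le q(-a_1)=2h-\sigma a_1$ we get $q(-a_1)\le2h$ and $q(b_1)=2h+\sigma b_1\le2(d+1)h$.
So we can take $a'=\max(a,a_1)$ and $b'=b_1$.

Starting from $(t,t,\omega(t)+K\e)$ and iterating, we obtain
\[
\omega\big(d^{-1/2}(1+\eta)^{k/2}t\big)\le2(2d+2)^k(\omega(t)+K\e),\quad k\ge0.
\]
Since $\Om_2$ contains a ball and the oscillation of $v$ on $\bO_2$ is bounded in terms of $\Om_1,\Om_2$, we have $\omega(t)\ge ct-C$.
So there is $t_*\ge{\rm diam}\,\Om_1$, depending only on $\Om_1,\Om_2$, with $\omega(t_*)\ge1$.
For $t\le t_*$, choose the least $k$ with $d^{-1/2}(1+\eta)^{k/2}t\ge t_*$. This gives
\[
\omega(t)+K\e\ge ct^p,\qquad p:=2\log(2d+2)/\log(1+\eta).
\]
Apply this with $z=(x+x_y)/2$ and $z+te=x$.
Since $x_y$ is a minimizer, the left hand side of (\ref{conv}) is at least $\varphi(x)+\varphi(x_y)-2\varphi(z)=\omega(t)$. $\Box$

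\subsection{Lemmas for the proof of Theorem \ref{T2}}

In this subsection (A2) and (A3) hold and $0<\e\le1$.
We use two properties of a bounded connected $C^1$ domain $\Om$.
First, it satisfies a uniform interior cone condition.
Second, any $x,x'\in\bO$ are joined in $\bO$ by a path of length at most $C|x-x'|$, so Taylor's formula holds with the usual remainder bounds.
Put
\begin{gather*}
w_1:=\varphi_\e-\varphi_0,\quad w_2:=\psi_\e-\psi_0,\quad\tilde w:=w_2\circ T,\quad X':=T^{-1}(Y),\\
L:=\sqrt\e+\sup_{\Om_1}|\nabla w_1|+\sup_{\Om_2}|\nabla w_2|.
\end{gather*}
Our aim is the bound $L\le C\sqrt\e$.
Note that $X$ and $X'$ have the same law $\mu_1$.
The density of $\pi_\e$ with respect to $\mu_1\times\mu_2$ is $\exp(-(\Gamma+w_1+w_2)/\e)$, and
\begin{equation}\label{dw}
\begin{split}
\nabla w_1(x)&=-E[\nabla_x\Gamma(x,Y)|X=x],\\
\nabla^2w_1(x)&=-E[\nabla_{xx}^2\Gamma(x,Y)|X=x]+\e^{-1}{\rm Cov}(\nabla_x\Gamma(x,Y)|X=x).
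\end{split}
\end{equation}
Similar formulas hold for $w_2$. In particular, $L\le C$.

\begin{lm}\label{Lcost}
The matrix $A(x):=\nabla^2_{xx}\Gamma(x,T(x))$ is positive definite on $\bO_1$, and $\Gamma(x,y)\asymp|y-T(x)|^2$.
For $x,x'\in\bO_1$ and $h:=x'-x$,
\begin{align*}
\Gamma(x,T(x'))&=\tfrac12\la A(x)h,h\ra+O(|h|^{2+\alpha}),\\
\nabla_x\Gamma(x,T(x'))&=-A(x)h+O(|h|^{1+\alpha}).
\end{align*}
Under (A4), the last error is $O(|h|^2)$, and $\nabla_{x'}[\Gamma(x,T(x'))]=A(x')h+O(|h|^2)$.
\end{lm}
(Proof)
The gradient of $\Gamma$ vanishes on the graph of $T$.
Differentiating along the graph gives $\Gamma_{xx}+\Gamma_{xy}\nabla T=0$ and $\Gamma_{yx}+\Gamma_{yy}\nabla T=0$ there.
Since $\Gamma_{yx}=-s_{yx}$ is invertible, the nonnegative matrix $\Gamma_{yy}$ is positive definite, and so is $A=(\nabla T)^t\Gamma_{yy}\nabla T$.
The expansions now follow from Taylor's formula.
They give $\Gamma\asymp|y-T(x)|^2$ near the graph, and compactness gives it elsewhere. $\Box$

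\begin{lm}\label{Lmom}
Put $N(x):=\exp((w_1(x)+\tilde w(x))/\e)$. For $x\in\bO_1$ and $k\ge1$:

\noindent(i) $c(\e/L)^d\le N(x)\le C\e^{d/2}\exp(CL^2/\e)$.

\noindent(ii) $E[|X'-X|^k|X=x]+E[|X'-X|^k|X'=x]\le C_kL^k$.

\noindent(iii) $\nabla w_1(x)=A(x)E[X'-X|X=x]+O(L^{1+\alpha})$.

\noindent Under (A4), the error in (iii) is $O(L^2)$, and $\nabla\tilde w(x)=-A(x)E[X'-X|X'=x]+O(L^2)$.
\end{lm}
(Proof)
The law of $Y$ given $X=x$ is
\begin{equation}\label{cond}
N(x)^{-1}e^{-\Phi(y)/\e}\mu_2(dy),\qquad\Phi(y):=\Gamma(x,y)+w_2(y)-w_2(T(x)).
\end{equation}
With $z:=y-T(x)$, Lemma \ref{Lcost} gives
\begin{equation}\label{Phi}
c|z|^2-CL|z|\le\Phi(y)\le C|z|^2+CL|z|.
\end{equation}
The lower bound in (i) follows by integrating over $|z|\le\e/L\le\sqrt\e$, and the upper bound by a Gaussian integration.
If $C_1$ is large, then $\Phi\ge c|z|^2$ for $|z|\ge C_1L$.
This region contributes to the $k$-th moment of $z$ at most
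\[
C(L/\e)^d\int_{|z|\ge C_1L}|z|^ke^{-c|z|^2/\e}dz\le C_k\e^{k/2}(L/\sqrt\e)^de^{-cL^2/\e}\le C_kL^k.
\]
Since $T$ is bi-Lipschitz, this and the symmetric argument prove (ii).
The remaining statements follow from (ii), (\ref{dw}) and Lemma \ref{Lcost}. $\Box$

\begin{lm}\label{Lzero}
$L\to0$ as $\e\to0$.
\end{lm}
(Proof)
Normalize $w_1$ to vanish at a fixed point.
The functions $w_1,w_2$ are uniformly Lipschitz, and they are bounded by Lemma \ref{Lmom} (i).
Along a subsequence they converge uniformly to functions $\bar w_1,\bar w_2$, and $\pi_\e$ converges weakly to a coupling $\pi$.
The function $\Gamma(x,y)+\bar w_1(x)+\bar w_2(y)$ is nonnegative, since otherwise the mass of $\pi_\e$ would diverge.
It vanishes $\pi$-a.e., since the density of $\pi_\e$ tends to $0$ locally uniformly where this function is positive.
Thus $\bar w_1+\bar w_2\circ T\ge0$ and
\[
0\le\int\Gamma d\pi=-\int(\bar w_1+\bar w_2\circ T)d\mu_1.
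\]
Hence $\bar w_2\circ T=-\bar w_1$, and $\bar w_1(x')-\bar w_1(x)\le\Gamma(x,T(x'))\le C|x-x'|^2$ for all $x,x'$.
So $\bar w_1$ and $\bar w_2$ are constant, and ${\rm osc}\,w_i\to0$ as $\e\to0$.
By (\ref{cond}), the law of $Y$ given $X=x$ then concentrates at $T(x)$, uniformly in $x$.
By (\ref{dw}), $\nabla w_1\to0$ uniformly. The same holds for $\nabla w_2$. $\Box$

\medskip
The next lemma is the key estimate. It shows that averages of $\nabla w_1$ over scales much larger than $L$ are much smaller than $L$.

\begin{lm}\label{Lavg}
Let $x_0\in\bO_1$ and $L\le\rho\le1+{\rm diam}\,\Om_1$.
Let $F(x)=\rho^{-d}F_1((x-x_0)/\rho)$, where $F_1\in C_0^\infty(B_1;\R^d)$.
Then, with $C$ depending on $F_1$ only through a bound on $\|F_1\|_{C^2}$,
\begin{equation}\label{avg1}
\Big|\int_{\Om_1}\la F,\nabla w_1\ra dx\Big|\le CL^{1+\alpha}\rho^{-\alpha}.
\end{equation}
Under (A4),
\begin{equation}\label{avg2}
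\Big|\int_{\Om_1}\la F,\nabla(w_1-\tilde w)\ra dx\Big|\le C(L^2\rho^{-\alpha}+L^{2+\alpha}\rho^{-1-\alpha}).
\end{equation}
\end{lm}
(Proof)
Let $k=1$ for (\ref{avg1}) and $k=2$ for (\ref{avg2}).
The matrix $a:=f_1A^{-1}$ is symmetric, uniformly elliptic and of class $C^{k-1,\alpha}$, and $\partial\Om_1$ is of class $C^{k,\alpha}$.
For $G\in L^2(\Om_1;\R^d)$, let $\zeta_G\in H^1(\Om_1)$ solve the Neumann problem
\begin{equation}\label{neu}
\int_{\Om_1}\la a\nabla\zeta_G,\nabla g\ra dx=\int_{\Om_1}\la G,\nabla g\ra dx,\quad g\in H^1(\Om_1).
\end{equation}
Then $\|\nabla\zeta_G\|_2\le C\|G\|_2$.
We use the local Schauder estimate for this problem (see \cite{Lie}).
For $x\in\bO_1$ and $R\le C$, with the left hand side taken over $\Om_1\cap B_{R/2}(x)$ and the right hand side over $\Om_1\cap B_R(x)$, it reads
\begin{equation}\label{sch}
\sup|\nabla\zeta_G|+R^{k-1+\alpha}[\nabla^k\zeta_G]_\alpha\le C\Big(R^{-d/2}\|\nabla\zeta_G\|_2+\sum_{j=0}^kR^j\sup|\nabla^jG|\Big).
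\end{equation}

We first estimate $\zeta:=\zeta_F$. We have $\|\nabla\zeta\|_2\le C\rho^{-d/2}$.
If $R\ge2\rho$ and $G$ vanishes on $B_R(x_0)$, then by (\ref{neu}) and (\ref{sch}),
\[
\Big|\int_{\Om_1}\la G,\nabla\zeta\ra dx\Big|=\Big|\int_{\Om_1}\la F,\nabla\zeta_G\ra dx\Big|\le CR^{-d/2}\|G\|_2.
\]
Hence the $L^2$ norm of $\nabla\zeta$ outside $B_R(x_0)$ is at most $CR^{-d/2}$.
Put $r(x):=\rho+|x-x_0|$ and $n:=d+k-1+\alpha$.
Apply (\ref{sch}) with $R=|x-x_0|/2$ if $|x-x_0|\ge4\rho$, and with $R=\rho$ otherwise. This gives
\begin{equation}\label{dec}
|\nabla\zeta|\le Cr(x)^{-d},\qquad[\nabla^k\zeta]_\alpha\le Cr(x)^{-n}\quad\hbox{on }\Om_1\cap B_{cr(x)}(x).
\end{equation}
In particular, $\|\nabla\zeta\|_1\le C\rho^{-\alpha}$.

For $h=x'-x$, put
\begin{align*}
{\cal R}_1(x,x')&:=\zeta(x')-\zeta(x)-\la\nabla\zeta(x),h\ra,\\
{\cal R}_2(x,x')&:=\zeta(x')-\zeta(x)-\tfrac12\la\nabla\zeta(x)+\nabla\zeta(x'),h\ra.
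\end{align*}
Then
\[
|{\cal R}_k(x,x')|\le C|h|^{k+\alpha}r(x)^{-n}(1+|h|/\rho)^n.
\]
Indeed, for $|h|\le cr(x)$ this follows from (\ref{dec}) and Taylor's formula.
For $|h|>cr(x)$ it follows from $|{\cal R}_k|\le C\rho^{-d}|h|$.
Since $L\le\rho$, Lemma \ref{Lmom} (ii) gives
\begin{equation}\label{rem}
E|{\cal R}_k(X,X')|\le CL^{k+\alpha}\int r(x)^{-n}dx\le CL^{k+\alpha}\rho^{1-k-\alpha}.
\end{equation}

Now take $g=w_1$ in (\ref{neu}) and use Lemma \ref{Lmom} (iii):
\[
\int_{\Om_1}\la F,\nabla w_1\ra dx=\int\la\nabla\zeta,A^{-1}\nabla w_1\ra d\mu_1=E\la\nabla\zeta(X),X'-X\ra+O(L^{1+\alpha}\rho^{-\alpha}).
\]
Since $X$ and $X'$ have the same law, the expectation equals $-E{\cal R}_1(X,X')$. So (\ref{rem}) proves (\ref{avg1}).
Under (A4), the choice $g=w_1-\tilde w$ gives in the same way
\[
\int_{\Om_1}\la F,\nabla(w_1-\tilde w)\ra dx=-2E{\cal R}_2(X,X')+O(L^2\rho^{-\alpha}),
\]
and (\ref{rem}) proves (\ref{avg2}). $\Box$

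\medskip
The last lemma rests on the J\"orgens--Calabi--Pogorelov theorem: a convex Alexandrov solution of $\det\nabla^2u=1$ on $\R^d$ is a quadratic polynomial (see \cite{CY,F}).

\begin{lm}\label{Lliou}
Let $U$ be $\R^d$ or an open half space, and let $A$ be a positive definite matrix.
Let $W,\tilde W$ be Lipschitz functions on $\overline U$ such that
\[
G(\xi,\xi'):=\tfrac12\la A(\xi'-\xi),\xi'-\xi\ra+W(\xi)+\tilde W(\xi')\ge0.
\]
Suppose that a measure $\Pi$ is concentrated on $\{G=0\}$ and that both its marginals are the Lebesgue measure on $U$.
Then $\nabla W$ is a constant $b$, and $G(\xi,\xi')=\frac12|A^{1/2}(\xi'-\xi-A^{-1}b)|^2$.
\end{lm}
(Proof)
After an affine change of variables, $A=I$ and $U$ is $\R^d$ or $\{\xi_d>0\}$.
In the second case, extend $W,\tilde W$ evenly in $\xi_d$ and add to $\Pi$ its mirror image.
The inequality $G\ge0$ persists, because reflecting one of two points of $\overline U$ does not decrease their distance.
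So we may assume that $U=\R^d$.

Put $u:=|\xi|^2/2+W$ and $\tilde u:=|\xi|^2/2+\tilde W$.
Then $u(\xi)+\tilde u(\xi')\ge\la\xi,\xi'\ra$, with equality $\Pi$-a.e.
Hence $u=\tilde u^*$ and $\tilde u=u^*$ almost everywhere, and by continuity everywhere.
Since $u^*$ is differentiable a.e., we have $\xi=\nabla u^*(\xi')$, $\Pi$-a.e.
For a compact set $E$, it follows that
\[
|\partial u(E)|=\Pi(\R^d\times\partial u(E))=\Pi(E\times\R^d)=|E|.
\]
Thus $u$ is an Alexandrov solution of $\det\nabla^2u=1$, and so it is quadratic.
Since $W$ is Lipschitz, $W$ is affine. The formula for $G$ follows from $\tilde u=u^*$. $\Box$

\section{Proof of main results}

\noindent
(Proof of Theorem \ref{T1})
We prove (\ref{hol}) for $\psi$, which suffices by symmetry. Put $\beta:=1/(p-1)$.
By Lemma \ref{Lconv} and Lemma \ref{Llc} (i), $E[|X-x_y|^p|Y=y]\le C\e$ for all $y\in\R^d$.
Hence, by (\ref{der}),
\begin{equation}\label{small}
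|\nabla\psi(y)-x_y|\le C\e^{1/p},\qquad|\nabla^2\psi(y)|\le C\e^{2/p-1}.
\end{equation}
Adding (\ref{conv}) for $y$ at $x_{y'}$ and for $y'$ at $x_y$, we obtain
\[
2c|x_y-x_{y'}|^p\le\la y-y',x_y-x_{y'}\ra+2K\e.
\]
So $|x_y-x_{y'}|\le C(|y-y'|^\beta+\e^{1/p})$.
If $|y-y'|\ge\e^{1-1/p}$, this and the first bound in (\ref{small}) give (\ref{hol}).
Otherwise the second bound in (\ref{small}) gives it.

We next prove (\ref{maup}) and (\ref{malow}). Fix $x\in\Om_1$.
The law of $Y$ given $X=x$ has mean $y:=\nabla\varphi(x)$ and covariance $\Sigma:=\e\nabla^2\varphi(x)$.
Its function $\Lambda$ from Lemma \ref{Llc} satisfies
\[
\e\Lambda((x'-x)/\e)=\varphi(x')-\varphi(x)-\la y,x'-x\ra.
\]
Lemma \ref{Llc} (ii) and the second equation in (\ref{sys}) give
\begin{equation}\label{ma}
(\det\Sigma)^{1/2}\asymp\exp\Big(\frac{\varphi(x)+\psi(y)-\la x,y\ra}{\e}\Big)=\int_{\Om_1}e^{-\Lambda((x'-x)/\e)}f_1(x')dx'.
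\end{equation}
By Lemma \ref{Llc} (iii), the integral is at most $C\e^d(\det\Sigma)^{-1/2}$. This proves (\ref{maup}).

On the ellipsoid ${\cal E}:=\{x+\e\theta:|\Sigma^{1/2}\theta|\le c\}$, the integrand in (\ref{ma}) is at least $cf_1$.
By (\ref{conv}) with $x_y=x$, every point of ${\cal E}\cap\bO_1$ is within $C\e^{1/p}$ of $x$.
If ${\rm dist}(x,\partial\Om_1)$ exceeds this number, then ${\cal E}\subset\Om_1$ by convexity.
The integral is then at least $c|{\cal E}|\ge c\e^d(\det\Sigma)^{-1/2}$.
Since $1/p=\beta/(1+\beta)$, this proves (\ref{malow}). $\Box$

\medskip\noindent
(Proof of Corollary \ref{CW})
Fix a compact subset of $\Om_1$.
For $\e$ bounded below, (\ref{der}) bounds the Hessian.
For small $\e$ and $x$ in the compact set, consider the section
\[
\{x':\varphi(x')<\varphi(x)+\la\nabla\varphi(x),x'-x\ra+h_0\},
\]
where $h_0>0$ is small and independent of $\e$.
By (\ref{conv}), it lies in the region where (\ref{maup}) and (\ref{malow}) hold.
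It contains $B_{ch_0}(x)$, since $\nabla\varphi$ is bounded.
By \cite{DFS}, a convex solution of $c\le\det\nabla^2\varphi\le C$ in such a section has an interior $W^{2,1+\gamma}$ bound, where $\gamma>0$ depends only on $d$ and $C/c$.
A covering argument completes the proof. $\Box$

\medskip\noindent
(Proof of Corollary \ref{CM})
By (\ref{der}), $\nabla\varphi_\e$ is bounded independently of $\e$.
Hence $p_\e\asymp1$ on $B_r$, and (A1) holds with $\kappa$ independent of $\e$.
Apply (\ref{hol}) and the Arzel\`a--Ascoli theorem. $\Box$

\medskip\noindent
(Proof of Theorem \ref{T2})
We first prove that $L\le C\sqrt\e$.
If not, there is a sequence $\e_n$ such that $\delta_n:=\e_n/L_n^2\to0$.
Since $L_n$ is bounded, $\e_n\to0$, and $L_n\to0$ by Lemma \ref{Lzero}.
By symmetry, we may assume that there are points $x_n\in\bO_1$ with $x_n\to x_\infty$ and
\begin{equation}\label{big}
|\nabla w_1(x_n)|\ge L_n/3.
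\end{equation}
Write $x=x_n+L_n\xi$, $x'=x_n+L_n\xi'$ and $U_n:=(\Om_1-x_n)/L_n$, and put
\begin{gather*}
W_n(\xi):=\frac{w_1(x)-w_1(x_n)}{L_n^2},\qquad\tilde W_n(\xi'):=\frac{\tilde w(x')+w_1(x_n)-d\e_n\log L_n}{L_n^2},\\
G_n(\xi,\xi'):=L_n^{-2}\Gamma(x,T(x'))+W_n(\xi)+\tilde W_n(\xi').
\end{gather*}
The functions $W_n,\tilde W_n$ are uniformly Lipschitz, and we extend them to $\R^d$ with the same Lipschitz constants.
We have $W_n(0)=0$, and $\tilde W_n(0)=\delta_n\log(N(x_n)/L_n^d)$ is bounded by Lemma \ref{Lmom} (i).
Along a subsequence, $W_n\to W$ and $\tilde W_n\to\tilde W$ locally uniformly.
Since $\partial\Om_1$ is $C^1$, we may also assume that $U_n$ converges locally to a set $U$ that is $\R^d$ or a half space, with $0\in\overline U$.
By Lemma \ref{Lcost}, $G_n$ converges locally uniformly to the function $G$ of Lemma \ref{Lliou}, with $A=A(x_\infty)$.

Let $\Pi_n$ be $L_n^{-d}$ times the law of $(X,X')$ in the variables $(\xi,\xi')$. Then
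\[
\Pi_n(d\xi d\xi')=f_1(x)f_1(x')e^{-G_n(\xi,\xi')/\delta_n}d\xi d\xi'\quad\hbox{on }U_n\times U_n,
\]
and both marginals of $\Pi_n$ equal $f_1(x_n+L_n\xi)1_{U_n}(\xi)d\xi$.
By Lemma \ref{Lmom} (ii), the conditional moments of $\xi'-\xi$, given either variable, are uniformly bounded.
Hence a subsequence of $\Pi_n$ converges vaguely to a measure whose marginals are both $f_1(x_\infty)1_U(\xi)d\xi$.
As in the proof of Lemma \ref{Lzero}, $G\ge0$ on $\overline U\times\overline U$, and this measure is concentrated on $\{G=0\}$.
By Lemma \ref{Lliou}, $\nabla W$ is a constant $b$ on $U$, and $G(0,\cdot)$ vanishes only at $A^{-1}b$.

The law of $\xi'$ given $\xi=0$ has the density $f_1(x')e^{-G_n(0,\xi')/\delta_n}$ on $U_n$ and has bounded moments.
So its mean converges to $A^{-1}b$.
By Lemma \ref{Lmom} (iii), $\nabla w_1(x_n)/L_n\to b$. By (\ref{big}), $|b|\ge1/3$.

Let $\chi\in C_0^\infty(B_1)$ be a radial probability density and let $M\ge1$.
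Apply (\ref{avg1}) with $x_0=x_n$, $\rho=ML_n$ and $F_1=\chi b/|b|$, and divide by $L_n$:
\[
\int_{U_n}M^{-d}\chi(\xi/M)\la b/|b|,\nabla W_n(\xi)\ra d\xi\le CM^{-\alpha}.
\]
The gradients $\nabla W_n$ are bounded and converge weakly to $b$ on $U$.
So the left hand side converges to $|b|\int_UM^{-d}\chi(\xi/M)d\xi\ge1/6$.
Since $C$ does not depend on $M$, this is a contradiction for large $M$.

We have proved that $L\le C\sqrt\e$, which is the first bound in (\ref{main}).
The second follows from (\ref{dw}) and Lemma \ref{Lmom} (ii), since $|\nabla_x\Gamma(X,Y)|\le C|X'-X|$.
Lemma \ref{Lmom} (i) now gives $N\asymp\e^{d/2}$, and (\ref{gauss}) follows from (\ref{cond}) and (\ref{Phi}).

Finally, suppose that (A4) holds. We may assume that $\e$ is small.
Since $N\asymp\e^{d/2}$, we have ${\rm osc}(w_1+\tilde w)\le C\e$.
It remains to bound the oscillation of $g:=w_1-\tilde w$.
By the cone condition, there are $\rho_0,\theta\in(0,1/2)$ such that every $x_0\in\bO_1$ has a unit vector $e$ with $x_0+\rho B_{2\theta}(e/2)\subset\Om_1$ for $0<\rho\le\rho_0$.
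Put $\chi_e(z):=\theta^{-d}\chi((z-e/2)/\theta)$ and
\[
m(\rho):=\int g(x_0+\rho z)\chi_e(z)dz.
\]
The derivative $m'(\rho)$ is the integral in (\ref{avg2}) with $F_1(z)=z\chi_e(z)$. Hence
\[
|m(\rho_0)-m(L)|\le C\int_L^{\rho_0}(L^2\rho^{-\alpha}+L^{2+\alpha}\rho^{-1-\alpha})d\rho\le CL^2.
\]
Also $|m(L)-g(x_0)|\le CL^2$, because $|\nabla g|\le CL$.
The number $m(\rho_0)$ is the integral of $g$ against a translate of a fixed smooth probability density, supported in a fixed compact subset of $\Om_1$.
Since $\Om_1$ is connected, two such translates differ by the divergence of a smooth vector field that is compactly supported in $\Om_1$ and bounded in $C^2$.
By (\ref{avg2}) with $\rho=1+{\rm diam}\,\Om_1$, the corresponding values of $m(\rho_0)$ differ by at most $CL^2$.
Therefore ${\rm osc}\,g\le CL^2\le C\e$. $\Box$

\medskip\noindent
(Proof of Corollary \ref{CC})
By \cite{C92}, $T=\nabla\varphi_0$ is H\"older continuous on $\bO_1$.
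So $\det\nabla^2\varphi_0=f_1/f_2(T)$ is positive and H\"older continuous.
By \cite[Theorem 1.1]{CLW}, for such a right hand side and convex $C^{1,1}$ domains, $\varphi_0\in C^{2,\alpha}(\bO_1)$ for some $\alpha\in(0,1)$.
Then $\nabla^2\varphi_0\ge cI$, and (A2) and (A3) hold with $\psi_0$ the Legendre transform of $\varphi_0$.
Thus Theorem \ref{T2} applies.

For $x\in\bO_1$, the set $\Om_2\cap B_{\sqrt\e}(T(x))$ contains a ball of radius $c\sqrt\e$.
On this ball, the density of $Y$ given $X=x$ is at least $c\e^{-d/2}$, by (\ref{cond}) and (\ref{Phi}).
By (\ref{der}), this gives the lower bound in (\ref{two}).
By symmetry, $\nabla^2\psi_\e\ge cI$ on the convex set $\Om_2$.
For every $x\in\R^d$, the law of $Y$ given $X=x$ is therefore a bounded perturbation of a $(c/\e)$-uniformly log-concave measure.
By the Bakry--\'Emery and Holley--Stroock theorems (see \cite{BGL}), it satisfies the logarithmic Sobolev inequality with constant $C\e$.
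Its covariance is thus at most $C\e I$, which completes the proof of (\ref{two}).

It remains to prove the lower bounds on $w_1=\varphi_\e-\varphi_0$.
Let $x_0\in\partial\Om_1$, and let $\nu$ be the inner unit normal of $\Om_2$ at $T(x_0)$.
Since $\la\nu,y-T(x_0)\ra\ge0$ on $\Om_2$, the ball used above gives
\begin{equation}\label{bd}
\la\nu,\nabla w_1(x_0)\ra=E[\la\nu,Y-T(x_0)\ra|X=x_0]\ge c_1\sqrt\e.
\end{equation}
This proves the first relation in (\ref{sharp}).
Let $M$ be large and $\rho=M\sqrt\e$, and suppose that $\sup_{\Om_1}|\nabla^2w_1|\le c_1/(2M)$.
Then $\la\nu,\nabla w_1\ra\ge c_1\sqrt\e/2$ on $\Om_1\cap B_\rho(x_0)$.
For small $\e$, (\ref{avg1}) with $F_1=\chi\nu$ gives $c\sqrt\e\le C\sqrt\e M^{-\alpha}$, which is false for a large fixed $M$.
This proves the second relation.

Finally, by (\ref{bd}) there is a unit vector $e$ in the interior cone at $x_0$ with $|\la e,\nabla w_1(x_0)\ra|\ge c\sqrt\e$.
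Then $|w_1(x_0+te)-w_1(x_0)|\ge c\sqrt\e\,t-Ct^2$.
Taking $t$ to be a small multiple of $\sqrt\e$ gives ${\rm osc}\,w_1\ge c\e$. $\Box$

\medskip\noindent
(Proof of Corollary \ref{CS})
The entropy comparison below is the argument of \cite{CCGT} (see also \cite{DNP}). Its input is supplied by (\ref{two}).
Let $K_y$ denote the law of $X$ given $Y=y$ under $\pi_\e$, for $y\in\R^d$.
By the upper bound in (\ref{two}) for $\psi_\e$,
\begin{equation}\label{ent}
\e H(K_y|K_{y'})=\psi_\e(y')-\psi_\e(y)-\la\nabla\psi_\e(y),y'-y\ra\le C|y-y'|^2.
\end{equation}
As in the previous proof, $K_y$ satisfies the logarithmic Sobolev inequality with constant $C\e$.
By the Otto--Villani theorem (see \cite{BGL}),
\begin{equation}\label{tal}
W_2(\cdot,K_y)^2\le C\e H(\cdot|K_y).
\end{equation}

For a coupling $\pi(dxdy)=Q_y(dx)\mu_2'(dy)$ of $\mu_1$ and $\mu_2'$, put $J(\pi):=\e\int H(Q_y|K_y)\mu_2'(dy)$.
This differs from $\e H(\pi|\mu_1\times\mu_2')-\int\la x,y\ra d\pi$ by a constant.
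So $J$ is minimized by $\pi_\e'(dxdy)=K_y'(dx)\mu_2'(dy)$.
Let $(Z,Z')$ be a $W_2$-optimal coupling of $\mu_2$ and $\mu_2'$.
The kernel $Q_{y'}:=E[K_Z|Z'=y']$ defines a coupling of $\mu_1$ and $\mu_2'$.
By the convexity of $H$ and (\ref{ent}),
\[
J(\pi_\e')\le\e E[H(K_Z|K_{Z'})]\le CW_2(\mu_2,\mu_2')^2.
\]
By (\ref{ent}) and (\ref{tal}),
\begin{align*}
W_2(\pi_\e',\pi_\e)^2&\le E\big[|Z-Z'|^2+2W_2(K'_{Z'},K_{Z'})^2+2W_2(K_Z,K_{Z'})^2\big]\\
&\le CW_2(\mu_2,\mu_2')^2.\qquad\Box
\end{align*}

\begin{thebibliography}{99}

\bibitem{AL}
M. Avellaneda, F.-H. Lin,
Compactness methods in the theory of homogenization,
Comm. Pure Appl. Math. \textbf{40}, (1987), 803--847.

\bibitem{BGL}
D. Bakry, I. Gentil, M. Ledoux,
Analysis and Geometry of Markov Diffusion Operators,
Springer, 2014.

\bibitem{B}
A. Beurling,
An automorphism of product measures,
Ann. of Math. \textbf{72}, (1960), 189--200.

\bibitem{C92}
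L. A. Caffarelli,
Boundary regularity of maps with convex potentials,
Comm. Pure Appl. Math. \textbf{45}, (1992), 1141--1151.

\bibitem{C96}
L. A. Caffarelli,
Boundary regularity of maps with convex potentials II,
Ann. of Math. \textbf{144}, (1996), 453--496.

\bibitem{CLW}
S. Chen, J. Liu, X.-J. Wang,
Global regularity for the Monge--Amp\`ere equation with natural boundary condition,
Ann. of Math. \textbf{194}, (2021), 745--793.

\bibitem{CY}
S.-Y. Cheng, S.-T. Yau,
Complete affine hypersurfaces, Part I,
Comm. Pure Appl. Math. \textbf{39}, (1986), 839--866.

\bibitem{CP}
S. Chewi, A.-A. Pooladian,
An entropic generalization of Caffarelli's contraction theorem via covariance inequalities,
C. R. Math. Acad. Sci. Paris \textbf{361}, (2023), 1471--1482.

\bibitem{CCGT}
A. Chiarini, G. Conforti, G. Greco, L. Tamanini,
A semiconcavity approach to stability of entropic plans and exponential convergence of Sinkhorn's algorithm,
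preprint, 2024.

\bibitem{CT}
T. C. Collins, F. Tong,
Boundary regularity of optimal transport maps on convex domains,
preprint, 2025.

\bibitem{Con}
G. Conforti,
Weak semiconvexity estimates for Schr\"odinger potentials and logarithmic Sobolev inequality for Schr\"odinger bridges,
Probab. Theory Related Fields \textbf{189}, (2024).

\bibitem{DFS}
G. De Philippis, A. Figalli, O. Savin,
A note on interior $W^{2,1+\e}$ estimates for the Monge--Amp\`ere equation,
Math. Ann. \textbf{357}, (2013), 11--22.

\bibitem{DNP}
V. Divol, J. Niles-Weed, A.-A. Pooladian,
Tight stability bounds for entropic Brenier maps,
Int. Math. Res. Not., (2025).

\bibitem{FGP}
M. Fathi, N. Gozlan, M. Prod'homme,
A proof of the Caffarelli contraction theorem via entropic regularization,
Calc. Var. Partial Differential Equations \textbf{59}, (2020).

\bibitem{F}
A. Figalli,
The Monge--Amp\`ere Equation and Its Applications,
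European Mathematical Society, 2017.

\bibitem{GK1}
R. S. Gvalani, L. Koch,
Uniform large-scale $\e$-regularity for entropic optimal transport,
preprint, 2025.

\bibitem{GK2}
R. S. Gvalani, L. Koch,
Sparsity and uniform regularity for regularised optimal transport,
arXiv:2601.05130.

\bibitem{J}
B. Jamison,
Reciprocal processes,
Z. Wahr. verw. Gebiete \textbf{30}, (1974), 65--86.

\bibitem{JS}
Y. Jhaveri, O. Savin,
On the regularity of optimal transports between degenerate densities,
Arch. Ration. Mech. Anal. \textbf{245}, (2022), 819--861.

\bibitem{Leo}
C. L\'eonard,
A survey of the Schr\"odinger problem and some of its connections with optimal transport,
Discrete Contin. Dyn. Syst. \textbf{34}, (2014), 1533--1574.

\bibitem{Lie}
G. M. Lieberman,
Oblique Derivative Problems for Elliptic Equations,
World Scientific, 2013.

\bibitem{LR}
P. L\'opez-Rivera,
A uniform rate of convergence for the entropic potentials in the quadratic Euclidean setting,
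preprint, 2025.

\bibitem{M04}
T. Mikami,
Monge's problem with a quadratic cost by the zero-noise limit of $h$-path processes,
Probab. Theory Related Fields \textbf{129}, (2004), 245--260.

\bibitem{M}
T. Mikami,
Regularity of Schr\"odinger's functional equation in the weak topology and moment measures,
arXiv:1812.10908.

\bibitem{MP}
G. Mulcahy, S. Pal,
Diffusion approximations to Schr\"odinger bridges and the convergence of entropic potentials,
arXiv:2609.22595.

\bibitem{NW}
M. Nutz, J. Wiesel,
Entropic optimal transport: convergence of potentials,
Probab. Theory Related Fields \textbf{184}, (2022), 401--424.

\bibitem{PNW}
A.-A. Pooladian, J. Niles-Weed,
Entropic estimation of optimal transport maps,
arXiv:2109.12004.

\bibitem{S}
E. Schr\"odinger,
\"Uber die Umkehrung der Naturgesetze,
Sitz. Ber. Preuss. Akad. Wiss. Berlin, Phys. Math., (1931), 144--153.

\bibitem{U}
J. Urbas,
On the second boundary value problem for equations of Monge--Amp\`ere type,
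J. Reine Angew. Math. \textbf{487}, (1997), 115--124.

\end{thebibliography}
\end{document}
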